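\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\V}{\mathcal V}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[Kobayashi completeness in $\C^2$]{Kobayashi completeness in $\C^2$: the exact modulus of continuity for balanced domains, and all pseudoconvex domains of class $C^{1,\alpha}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly which moduli of continuity of the Minkowski function force a bounded balanced pseudoconvex domain in $\C^2$ to be Kobayashi complete. For the modulus $t^{1/(\log\log(1/t))^\beta}$, an incomplete domain exists if and only if $\beta>2$. In particular, H\"older continuity implies completeness. We also prove that every bounded pseudoconvex domain in $\C^2$ with $C^{1,\alpha}$ boundary is Kobayashi complete, with no assumption of symmetry or finite type.
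\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Previous results}
Let $G=\{h<1\}\subset\C^n$ be a bounded balanced pseudoconvex domain with Minkowski function $h$. Barth \cite{Ba} showed that completeness of the Kobayashi distance $k_G$ forces $h$ to be continuous. Jarnicki and Pflug \cite{JP} showed that continuity is not sufficient for $n\ge3$, and Edigarian \cite{E1} showed this for $n=2$. His example has logarithmic wells of depth $2^{-j/2}$ and width about $\exp(-2^{7j/2})$, so its modulus of continuity is no better than $(\log\frac1t)^{-1/7}$. Pflug \cite[Problem 7.5.3]{PL} asked for a characterization of completeness in terms of $h$.

A related question is whether every smoothly bounded pseudoconvex domain is Kobayashi complete \cite[Problem 7.5.1]{PL}. The answer is yes for strongly pseudoconvex domains (Graham \cite{Gr}), for finite type in $\C^2$ (by the peak functions of Bedford and Forn\ae ss \cite{BF}), and for finite type in every dimension (Edigarian \cite{E2}). The paper \cite{E2} also gives a $C^\infty$ counterexample in $\C^3$. To my knowledge the question has remained open in $\C^2$.

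\subsection*{New results}
A \emph{modulus} is a continuous, concave, strictly increasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. We say that $h$ \emph{has modulus $\omega$} if $|h(Z)-h(Z')|\le C\omega(|Z-Z'|)$ on the unit sphere for some $C$. For large $L$ put
\[
X(L)=\log\frac1{\omega^{-1}(e^{-L})},\qquad I(\omega)=\int^\infty\frac{\log L}{X(L)}\,dL .
\]

\begin{mainthm}\label{A}
Let $\omega$ be a modulus.
\begin{enumerate}
\item[(a)] If $I(\omega)<\infty$, there is a bounded balanced pseudoconvex domain in $\C^2$ which is not Kobayashi complete and whose Minkowski function has modulus $\omega$. Its boundary is $C^\infty$ and strongly pseudoconvex outside one circle.
\item[(b)] If $I(\omega)=\infty$, every bounded balanced pseudoconvex domain in $\C^2$ whose Minkowski function has modulus $\omega$ is Kobayashi complete.
\end{enumerate}
\end{mainthm}

Part (a) strengthens the main theorem of \cite{E1}, and (b) shows that its condition on the modulus is optimal. If $\omega(t)=t^{1/(\log\log(1/t))^\beta}$ for small $t$, then $X(L)\sim L(\log L)^\beta$, so a counterexample exists exactly when $\beta>2$. Such a counterexample has modulus $\exp(-(\log\frac1t)^\theta)$ for every $\theta<1$. No counterexample has a H\"older continuous Minkowski function.

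The method of (b) extends to domains without symmetry.

\begin{mainthm}\label{B}
Every bounded pseudoconvex domain $\Omega\subset\C^2$ with $C^{1,\alpha}$ boundary, $0<\alpha<1$, is Kobayashi complete. More precisely, for each $p_0\in\Omega$ there are $c,C>0$ such that, for $p$ near $\partial\Omega$,
\[
k_\Omega(p_0,p)\ge c\log\log\frac1{\dist(p,\partial\Omega)}-C .
\]
\end{mainthm}

This answers \cite[Problem 7.5.1]{PL} in the remaining dimension. Both Theorem \ref{A}(b) and Theorem \ref{B} fail in $\C^3$; see Section \ref{s:three}.

The example uses the logarithmic wells and the homogenization of \cite{E1}. The gain comes from discs that cancel all earlier wells exactly. The function $\Lambda$ of Section \ref{s:bal} is modelled on Kiselman's Legendre transform for attenuating singularities. Section \ref{s:gen} uses the Alt--Caffarelli--Friedman monotonicity formula and a choice of scale as in Borel's growth lemma. Lemma \ref{crit} is a local form of a familiar criterion; compare \cite[Section 2]{E2}.

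\section{Preliminaries}

Write $D(z,r)$ for an open disc, $D_r=D(0,r)$ and $\D=D_1$. The Riesz measure of a subharmonic or superharmonic function $v$ is $|\Delta v|/2\pi$. We use the Riesz decomposition: a nonnegative superharmonic function on a disc is the Green potential of its Riesz measure plus a nonnegative harmonic function. A harmonic function $H\ge0$ on $D_r$ satisfies $|\nabla H(0)|\le2H(0)/r$.

For a measure $\nu$ of mass $|\nu|$ put $U^\nu(x)=\int\log\frac1{|x-a|}\,d\nu(a)$. Suppose that $\nu$ is dominated by the Riesz measure of $v$, and that $|v-v(x)|\le\epsilon$ on $\overline{D(x,t)}$. Jensen's formula gives
\begin{equation}\label{jensen}
\int\log^+\frac t{|x-a|}\,d\nu(a)\le\epsilon,\qquad\text{hence}\qquad U^\nu(x)\le\epsilon+|\nu|\log\frac1t .
\end{equation}

If $\Omega$ has finite diameter $d$, every holomorphic $\phi:\D\to\Omega$ satisfies $|\phi(\zeta)-\phi(0)|\le d|\zeta|$. Hence $|p-q|\le d\,k_\Omega(p,q)$. So $\Omega$ is complete if and only if no $k_\Omega$-Cauchy sequence tends to a boundary point.

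\begin{lemma}\label{crit}
Let $\Omega$ be bounded, let $V'\subset V$ be open neighbourhoods of $o\in\partial\Omega$, and let $\Phi$ be continuous on $\Omega\cap V'$. Suppose that
\[
\limsup_{\zeta\to0}\frac{\Phi(\phi(\zeta))-\Phi(\phi(0))}{|\zeta|}\le C
\]
for every holomorphic $\phi:\D\to\Omega\cap V$ with $\phi(0)\in V'$. Then there are $c,C'>0$ such that $|\Phi(p)-\Phi(q)|\le C'k_\Omega(p,q)$ whenever $|p-o|<c$ and $k_\Omega(p,q)<c$. In particular, if $|\Phi|\to\infty$ at $o$, no Cauchy sequence tends to $o$.
\end{lemma}

\begin{proof}
There is $\epsilon>0$ such that every holomorphic $\phi:\D\to\Omega$ with $|\phi(0)-o|<\epsilon$ maps $D_{2\epsilon}$ into $V'$. Apply the hypothesis to $\zeta\mapsto\phi(\zeta_0+\epsilon\zeta)$ for $|\zeta_0|<\epsilon$. The continuous function $\Phi\circ\phi$ then has upper Dini derivative at most $C/\epsilon$ in every direction on $D_\epsilon$, so it is $C/\epsilon$-Lipschitz there. A chain of discs of small total length starting near $o$ stays near $o$. Sum the Lipschitz estimate along such chains.
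\end{proof}

\section{The counterexample: proof of Theorem \ref{A}(a)}

Put
\[
Y_j=\min\{X(j),j^2\},\qquad \epsilon_j=e^{-Y_j},\qquad m_j=e^{-2j},\qquad a_j=(j!)^{-2}.
\]
Since $X$ is increasing and $I(\omega)<\infty$, we have
\[
\sum_j\frac{\log j}{Y_j}<\infty\qquad\text{and}\qquad \frac{Y_j}{j\log j}\to\infty .
\]
For the second assertion, consider the part of $I(\omega)$ over $[j/2,j]$. Choose $j_0\ge2$ with $\epsilon_j\le a_j^2$ for $j\ge j_0$. All indices below are at least $j_0$, and $M=\sum m_j<1$.

Let $\ell$ be a smooth radial subharmonic function equal to $\log|\zeta|$ for $|\zeta|\ge1$. Define
\[
\psi_j(\zeta)=m_j\Big[\ell\Big(\frac{\zeta-a_j}{\epsilon_j}\Big)+\log\frac{\epsilon_j}{a_j}\Big],\qquad
u(\zeta)=\frac{1-M}2\log(1+|\zeta|^2)+\sum_j\psi_j(\zeta).
\]
Then $\psi_j=m_j\log|1-\zeta/a_j|$ outside $D(a_j,\epsilon_j)$, and $\psi_j(a_j)\le-m_jY_j/2$.

\emph{Regularity.} On a fixed bounded set, $|\psi_j|\le Cj^2m_j$ and $\psi_j$ is $Cm_j/\epsilon_j$-Lipschitz. Since $\omega$ is concave and $\omega(\epsilon_j)\ge e^{-j}$, for $t=|x-y|$ we get
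\[
|\psi_j(x)-\psi_j(y)|\le Cj^2m_j\min\{1,t/\epsilon_j\}\le Cj^2m_j\frac{\omega(t)}{\omega(\epsilon_j)}\le Cj^2e^{-j}\omega(t).
\]
So $u$ is subharmonic, has modulus $\omega$ on bounded sets, and $u(0)=0$. Near any $\zeta\ne0$ all but finitely many $\psi_j$ are harmonic. Thus $u$ is smooth with $\Delta u>0$ on $\C\setminus\{0\}$. The function
\[
u(1/\xi)+\log|\xi|=\frac{1-M}2\log(1+|\xi|^2)+\sum_jm_j\log|\xi-1/a_j|
\]
is also smooth, with positive Laplacian, near $\xi=0$.

Therefore $h(z,w)=|w|e^{u(z/w)}$ extends to a continuous homogeneous function on $\C^2$, positive off the origin, with $\log h$ plurisubharmonic. It has modulus $\omega$. The domain $G=\{h<1\}$ is bounded, balanced and pseudoconvex. Its boundary is smooth and strongly pseudoconvex outside the circle $\{z=0,\ |w|=1\}$.

\emph{Incompleteness.} For $j>j_0$ and $|\zeta|<a_{j-1}/2$ write $u=\re H_j+v_j$, where
\[
H_j=\sum_{i<j}m_i\log(1-\zeta/a_i),\qquad v_j=\frac{1-M}2\log(1+|\zeta|^2)+\sum_{i\ge j}\psi_i .
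\]
On this disc, the sum of the positive parts of the terms of $v_j$ is at most
\[
a_{j-1}^2+\sum_{i\ge j}m_i\log\frac{a_{j-1}}{a_i}\le a_{j-1}^2+2\sum_{i\ge j}m_i(i-j+1)\log i<b_j:=C_0m_j\log j
\]
for a suitable constant $C_0$. Hence
\[
\phi_j(\zeta)=e^{-H_j(\zeta)-b_j}(\zeta,1),\qquad |\zeta|<a_{j-1}/2,
\]
takes values in $G$, because $\log h\circ\phi_j=v_j-b_j<0$. Put $P_j=\phi_j(a_j)$ and $Q_j=\phi_j(a_{j+1})$. Then
\[
k_G(P_j,Q_j)\le Ca_j/a_{j-1}=Cj^{-2},\qquad \log h(P_j)\le\psi_j(a_j)\le-m_jY_j/2 .
\]
Moreover $Q_j=e^{s_j}P_{j+1}$, where
\[
|s_j|=|m_j\log(1-a_{j+1}/a_j)+b_{j+1}-b_j|\le Cm_j\log j .
\]
The map $s\mapsto e^sP_{j+1}$ sends $\{|s|<m_{j+1}Y_{j+1}/2\}$ into $G$. So $k_G(Q_j,P_{j+1})\le C(\log j)/Y_{j+1}$ for large $j$.

It follows that $\sum k_G(P_j,P_{j+1})<\infty$. Since $H_j(a_j)=O(j^{-2})$, the Cauchy sequence $(P_j)$ tends to $(0,1)\in\partial G$. \qed

\section{Optimality: proof of Theorem \ref{A}(b)}\label{s:bal}

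After a unitary map and a dilation, a given boundary point is $(0,1)$. In the local coordinates $(z,w)\mapsto e^{-w}(z,1)$, the domain becomes
\[
\{\delta>0\},\qquad \delta(z,w)=\re w-u(z),\qquad u(z)=\log h(z,1).
\]
Here $u$ is subharmonic and has modulus $\omega$ on bounded sets. We restrict $z$ to $D^*=D_{1/6}$ and verify Lemma \ref{crit} at the origin.

Let $\mu$ be the Riesz measure of $u$ restricted to $D^*$. It has no atoms. If $\mu=0$, then $\delta$ is pluriharmonic and $\Phi=\log\delta$ works. Otherwise fix a small $m_0\in(0,|\mu|)$. For $0<m\le m_0$ we write $L=\log\frac1m$ and $X=X(L)$. Concavity of $\omega$ gives $X\ge L/2$ if $m_0$ is small. By \eqref{jensen} with $t=\omega^{-1}(m)$,
\begin{equation}\label{pot}
0\le U^\nu\le CmX\quad\text{on }D^*\qquad\text{if }0\le\nu\le\mu,\ |\nu|=m .
\end{equation}

\subsection*{An extremal function}
Let $B(L)=L\log L-L$. For $p=(z,w)$ with $0<\delta(p)<m_0$ define
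\[
\Lambda_\nu(p)=\frac{U^\nu(z)-\delta(p)}{|\nu|}+B\Big(\log\frac1{|\nu|}\Big),\qquad
\Lambda(p)=\sup_{0\le\nu\le\mu,\ 0<|\nu|\le m_0}\Lambda_\nu(p).
\]

We identify a maximizer. Put $N(R)=\int\log^+\frac R{|z-a|}\,d\mu(a)$. The pairs $(R,m)$ with $\mu(D(z,R))\le m\le\mu(\overline{D(z,R)})$ form a connected monotone curve. By the intermediate value theorem, one of them satisfies
\begin{equation}\label{balance}
\delta(p)=N(R)+m\log L,\qquad 0<m\le\delta(p),\qquad 0<R\le1/3 .
\end{equation}
Choose $\nu$ of mass $m$ with $\mu|_{D(z,R)}\le\nu\le\mu|_{\overline{D(z,R)}}$. Then $U^\nu(z)=N(R)+m\log\frac1R$.

A competitor $\nu'$ of mass $1/y$ has $U^{\nu'}(z)\le N(R)+y^{-1}\log\frac1R$. Therefore
\[
\Lambda_{\nu'}(p)\le\log\tfrac1R-y\,m\log L+B(\log y).
\]
The right side is concave in $y\ge1/m_0$ and has a critical point at $y=1/m$. So $\nu$ is a maximizer, and
\begin{equation}\label{value}
\Lambda(p)=\Lambda_\nu(p)=\log\tfrac1R-\log L+B(L)\ge B(L-1).
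\end{equation}
In particular $\Lambda\to\infty$ as $\delta\to0$.

The function $\Lambda$ is continuous. Indeed, \eqref{jensen} and \eqref{balance} give $\delta(p)\le C\omega(t)+m\log\frac1t+m\log L$ for all small $t$, so the maximizing masses are locally bounded below. Also the potentials $U^\nu$ are equicontinuous, since by \eqref{jensen} each is within $C\omega(t)$ of a $1/t$-Lipschitz function.

\subsection*{The derivative along a disc}
Keep $p,\nu,m,R$ as above. Let $\phi=(f,g)$ be a holomorphic map of $\D$ into $\{z\in D^*,\ \delta>0\}$ with $\phi(0)=p$. The function $\Lambda_\nu\circ\phi$ is harmonic near $0$. We claim that
\begin{equation}\label{claim}
|\nabla(\Lambda_\nu\circ\phi)(0)|\le CX .
\end{equation}

For $a\in D^*\setminus\{z\}$ write $\log\frac1{|f-a|}=G_a+q_a$. Here $G_a$ is the sum of the Green functions of $\D$ with poles at the zeros of $f-a$, and $q_a\ge0$ is harmonic. A Green function with value $x$ at $0$ has gradient of length $2\sinh x$ there. Since $\sinh$ is superadditive,
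\begin{equation}\label{sinh}
|\nabla G_a(0)|\le2\sinh G_a(0),\qquad |\nabla q_a(0)|\le2\log\frac1{|z-a|}.
\end{equation}
The Riesz decomposition gives $\delta\circ\phi=H+\int G_a\,d\mu$, with $H\ge0$ harmonic. Thus
\[
U^\nu\circ f-\delta\circ\phi=q-Z,\qquad q=\int q_a\,d\nu,\qquad Z=H+\int G_a\,d(\mu-\nu)\ge0 .
\]
The function $q$ is harmonic and $0\le q\le U^\nu\circ f\le CmX$. So $|\nabla q|\le CmX$ on $\overline D_{1/2}$. It remains to show that $|\nabla Z(0)|\le CmX$. We bound this gradient in two ways.

First, \eqref{balance} gives
\[
\int G_a(0)\,d\nu\le\delta(p)=\int\log\frac{LR}{|z-a|}\,d\nu .
\]
So some $a$ with $0<|z-a|\le R$ satisfies $e^{G_a(0)}\le LR/|z-a|$. For this $a$, \eqref{sinh} gives
\[
|f'(0)|\le|z-a|\Big(e^{G_a(0)}+2\log\frac1{|z-a|}\Big)\le LR+2R\log\frac1R\le CRX .
\]
The last step uses $m\log\frac1R\le U^\nu(z)\le CmX$. For every $a\in D^*$ with $|z-a|\ge R$ we now have
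\[
|\nabla G_a(0)|\le|f'(0)|/R+2\log\tfrac1R\le CX .
\]
By convexity, $2\sinh x\le xX/\log X$ for $0\le x\le\log X$. Combining the last two bounds with \eqref{sinh}, we get $|\nabla G_a(0)|\le C\,G_a(0)X/\log X$ for all these $a$. The corresponding $G_a$ are nonnegative and harmonic on a common neighbourhood of $0$. Integration against $\mu-\nu$ therefore gives
\begin{equation}\label{Z1}
|\nabla Z(0)|\le C\frac X{\log X}\,Z(0).
\end{equation}

Second, let $\rho\le1/2$ be maximal with $|f-z|\le2R$ on $\overline D_\rho$. By the Schwarz lemma $|f-z|<R$ on $D_{\rho/2}$, so $Z$ is harmonic there. Hence
\begin{equation}\label{Z2}
|\nabla Z(0)|\le4Z(0)/\rho .
\end{equation}

If $\rho<1/2$, there is $\zeta_0$ with $|\zeta_0|=\rho$ and $|f(\zeta_0)-z|=2R$. Then $q(\zeta_0)\le U^\nu(f(\zeta_0))\le m\log\frac1R$, and so
\[
q(0)\le m\log\tfrac1R+CmX\rho .
\]
This also holds for $\rho=1/2$, by \eqref{pot}. Since $q(0)-Z(0)=m\log\frac1R-m\log L$, we obtain
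\[
Z(0)\le m\log L+CmX\rho .
\]
By \eqref{Z1} and \eqref{Z2},
\[
|\nabla Z(0)|\le C(m\log L+mX\rho)\min\Big\{\frac X{\log X},\frac1\rho\Big\}\le CmX .
\]
This proves \eqref{claim}.

\subsection*{Conclusion}
For large $x$ define $\Psi$ by
\[
\Psi(B(x))=\int_{x_0}^x\frac{\log y}{X(y+1)}\,dy ,\qquad\text{so that}\qquad \Psi'(B(x))=\frac1{X(x+1)} .
\]
By \eqref{value}, $\Psi'(\Lambda(p))\le1/X(L)$. We have $\Lambda\circ\phi\ge\Lambda_\nu\circ\phi$ near $0$, with equality at $0$. So \eqref{claim} shows that $\Phi=-\Psi\circ\Lambda$ satisfies the hypothesis of Lemma \ref{crit}. Since $I(\omega)=\infty$, we have $|\Phi|\to\infty$ at the boundary point. \qed

\section{Proof of Theorem \ref{B}}\label{s:gen}

We first show that near an analytic disc the domain is approximately of the form studied in Section \ref{s:bal}. Lemma \ref{key} then replaces the estimate for $q$. Finally we apply Lemma \ref{crit} to a function defined by extremal holomorphic graphs.

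\subsection{Normalization}
Put
\[
\gamma=\alpha/30,\qquad b=(1+\gamma)^{-1/6}.
\]
Fix a boundary point. After a translation, a unitary map and a large dilation, this point is $0$, and in $D_{10}^2$ the domain is given by
\[
\delta(z,w):=\re w-\varphi(z,\im w)>0,\qquad \varphi(0)=0,\qquad \|d\varphi\|_{C^\alpha}\le\varepsilon_0 .
\]
The small constant $\varepsilon_0$ depends only on $\alpha$. Put $A=1+i\,\partial\varphi/\partial(\im w)$. Then
\begin{equation}\label{taylor}
|\delta(z,w+v)-\delta(z,w)-\re(A(z,w)v)|\le\varepsilon_0|v|^{1+\alpha}.
\end{equation}

Let $d(z,w)$ be the distance from $w$ to the complement of the slice $\{w':(z,w')\in\Omega\}$. By pseudoconvexity, $\log d$ is plurisuperharmonic. On $\Omega\cap D_2^2$ the function $d$ is $2$-Lipschitz, and
\begin{equation}\label{dist}
(1-\varepsilon_0)\delta\le d\le\delta,\qquad d=\delta/|A|+O(\delta^{1+\alpha}).
\end{equation}

From now on a \emph{disc} is a holomorphic map $\D\to\Omega\cap\D^2$. Until the last paragraph of this section, constants depend only on $\alpha$. We use a parameter $\eta\in(0,\eta_0]$, where $\eta_0=\eta_0(\alpha)$ is sufficiently small, and we write
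\[
L=\log\frac1\eta,\qquad E=\eta^{1+4\gamma}.
\]

\subsection{The domain near a disc}

\begin{lemma}\label{model}
Let $\phi$ be a disc with $\delta(\phi(0))\le\eta$. Then $\delta\circ\phi\le\eta^{1-\gamma}$ on $D_b$. Moreover, on $D_b$ there are a holomorphic function $\kappa=\kappa_\phi$ and a $C$-Lipschitz superharmonic function $S=S_\phi\ge0$ with the following properties. Put $J=J_\phi=|e^\kappa|/|A\circ\phi|$. Then
\begin{gather}
|\kappa|\le\tfrac1{10},\qquad \kappa(0)=\log A(\phi(0)),\qquad |\im\kappa-\arg A\circ\phi|\le\eta^{10\gamma},\label{m1}\\
S=J\,\delta\circ\phi+O(E),\label{m2}
\end{gather}
and for $|W|\le3$,
\begin{equation}\label{m3}
\big|J\,\delta(\phi+(0,e^{-\kappa}W))-J\,\delta(\phi)-\re W\big|\le\eta^{10\gamma}|W|+2\varepsilon_0|W|^{1+\alpha}.
\end{equation}
\end{lemma}

Note that $J(0)=1$, and that the right side of \eqref{m3} is $O(E)$ when $|W|\le\eta^{1-6\gamma}$.

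\begin{proof}
Put $b_1=\sqrt b$. Constants written $C_b$ do not depend on $\varepsilon_0$.

\emph{Step 1.} Let $T=\eta/\varepsilon_0$ and
\[
v=\log\frac{d(\phi+(0,T))}T+2\varepsilon_0 .
\]
This function is superharmonic. By \eqref{dist}, $v\ge\log(1+\delta\circ\phi/T)\ge0$ and $v(0)\le3\varepsilon_0$.

Let $|\zeta_1|\le b_1$. On $\overline{D(\zeta_1,T)}$ the function $v$ is $C_b/T$-Lipschitz, so $v\ge v(\zeta_1)-C_b$ there. The Green function of $\D$ with pole $\zeta_1$ is at most $\log\frac2T$ on $\partial D(\zeta_1,T)$, and at least $\log\frac1{b_1}$ at $0$. The minimum principle gives $v(\zeta_1)\le C_b+C_b\varepsilon_0\log\frac2T$. Choose $\varepsilon_0$ with $C_b\varepsilon_0\le\gamma/2$. Then $\delta\circ\phi\le Te^v\le\eta^{1-\gamma}$ on $\overline D_{b_1}$.

\emph{Step 2.} The function $\theta=\arg A\circ\phi$ has $C^\alpha$ norm at most $C_b\varepsilon_0$ on $\overline D_{b_1}$. By Privalov's theorem on conjugate functions there is $\kappa$, holomorphic on $D_{b_1}$ and continuous on its closure, with $\im\kappa=\theta$ on $\partial D_{b_1}$ and $|\kappa|\le C_b\varepsilon_0$.

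Now let $T=\eta^{1/2}$, and consider on $\overline D_{b_1}$ the maps
\[
\phi_\beta=\phi+(0,Te^{i\beta-\kappa}),\qquad |\beta|\le\pi/2-T^\alpha .
\]
By \eqref{taylor}, up to an error of at most $2\varepsilon_0T^{1+\alpha}$, the function $\delta\circ\phi_\beta$ equals
\[
\delta\circ\phi+T|(A\circ\phi)e^{-\kappa}|\cos(\beta+\theta-\im\kappa).
\]
For small $\varepsilon_0$ it follows that the image of $\phi_0$ and the boundaries of all $\phi_\beta$ lie in $\Omega$. By the continuity principle, all $\phi_\beta$ map into $\Omega$. The two extreme values of $\beta$ now give
\[
|\theta-\im\kappa|\le C(T^\alpha+\eta^{1-\gamma}/T)\le C\eta^{14\gamma}.
\]
Add a constant to $\kappa$ so that $\kappa(0)=\log A(\phi(0))$. This gives \eqref{m1}, and \eqref{m3} follows from \eqref{taylor}.

\emph{Step 3.} Finally let $T=\eta^{1-6\gamma}$. By \eqref{m3} and \eqref{dist}, the map $\phi+(0,Te^{-\kappa})$ takes values in $\Omega$, and
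\[
|e^\kappa|\,d(\phi+(0,Te^{-\kappa}))=T+J\,\delta\circ\phi+O(E).
\]
Define
\[
S=T\log\frac{|e^\kappa|\,d(\phi+(0,Te^{-\kappa}))}T+C'E .
\]
This function is superharmonic and $C$-Lipschitz on $D_b$. It satisfies \eqref{m2}, because $(\eta^{1-\gamma})^2/T=E$. It is nonnegative if $C'$ is large.
\end{proof}

\subsection{Graphs}
Fix $p=(z_0,w_0)\in\Omega$ close to $0$, and write $\delta_p=\delta(p)$. Put $p_t=(z_0,w_0-\delta_p+t)$. Then $\delta(p_t)=t$ and $A(p_t)=A(p)$.

A \emph{graph of radius $s$ and height $t$} (for $p$) is a disc
\[
\Gamma(\xi)=(z_0+s\xi,\psi(\xi))\qquad\text{with}\qquad\Gamma(0)=p_t .
\]
Let $\lambda(s)$ be the infimum of the heights of graphs of radius $s$, with $\inf\emptyset=\infty$. The function $\lambda$ is nondecreasing. Taking $\psi$ constant shows that $\lambda(s)\le s$ for $s\le1/4$. For heights at most $\eta_0$ we have $|\psi(0)|\le1/2$, so the Schwarz lemma gives
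\begin{equation}\label{room}
1-|\psi(\xi)|\ge(1-|\xi|)/3 .
\end{equation}

In Lemmas \ref{new}, \ref{transfer} and \ref{key}, $\Gamma$ is a graph of radius $s\ge\eta^2$ and height $t\le\eta$. Let $\mu$ be the Riesz measure of $S_\Gamma$. For $0<a<b$ put
\[
N_\Gamma(a)=\int\log^+\frac a{|\xi|}\,d\mu=S_\Gamma(0)-\frac1{2\pi}\int_0^{2\pi}S_\Gamma(ae^{i\theta})\,d\theta .
\]
This function is nondecreasing and convex in $\log a$, and
\begin{equation}\label{Nup}
N_\Gamma(a)\le S_\Gamma(0)=t+O(E).
\end{equation}

\begin{lemma}\label{new}
For $0<a\le b^2$ we have $\lambda(bas)\le N_\Gamma(a)+CE$.
\end{lemma}

\begin{proof}
Let $H$ be holomorphic on $D_a$, with $H(0)$ real and $\re H$ equal to the Poisson integral of $S_\Gamma|_{\partial D_a}$. Then $0\le\re H\le S_\Gamma$ and $H(0)\le2\eta$. So $|H|\le C\eta$ on $D_{ba}$.

Put $x=C'E-H(0)$ and $W=H(0)-H+A(p)x$. Since $\re A=1$, we have $S_\Gamma+\re W\ge C'E$. For large $C'$, formulas \eqref{m2}, \eqref{m3} and \eqref{room} show that $\Gamma+(0,e^{-\kappa_\Gamma}W)$ maps $D_{ba}$ into $\Omega\cap\D^2$. After rescaling, this is a graph of radius $bas$ and height $t+x=N_\Gamma(a)+O(E)$.
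\end{proof}

Now let $\phi=(f,g)$ be any disc with $\phi(0)=p_{t'}$ and $t'\le\eta$. Put
\[
F=\frac{f-z_0}s,\qquad W=e^{\kappa_\Gamma(F)}\,(g-\psi(F))\quad\text{where }|F|<b .
\]
Let $U$ be the component of $\{|\zeta|<b^2,\ |F|<b^2\}$ containing $0$. Note that $|F|\le2\eta^{-2}$ on $\D$.

\begin{lemma}\label{transfer}
On $U$ we have $S_\phi=S_\Gamma(F)+\re W+O(E)$.
\end{lemma}

\begin{proof}
Let $\widehat U$ be the component of $\{|\zeta|<b,\ |F|<b\}$ containing $0$. It is simply connected, by the maximum principle. Distances and balls in this proof refer to its hyperbolic metric.

\emph{Step 1: every point of $U$ is within distance $CL$ of $0$.} Take a smooth cutoff $\chi_0$ equal to $1$ on $D_{b^2}$ and compactly supported in $D_b$. On $\widehat U$, the function $\chi=\chi_0(\zeta)\chi_0(F)$ has compact support and equals $1$ on $U$. By Jensen's formula,
\[
\int_{\widehat U}|\nabla\chi|^2\le C+C\int_{D_b}\Delta\log(1+|F|^2)\le CL .
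\]
Given $\zeta\in U$, map $\widehat U$ conformally onto the strip $\{|\im|<1\}$ with $0\mapsto0$ and $\zeta\mapsto x\ge0$. Since $U$ is connected, its image meets every vertical cross-section over $[0,x]$. On each such section $\chi$ takes both values $0$ and $1$. The Dirichlet integral is conformally invariant, so it is at least $x/2$. Thus $x\le CL$, as required.

Fix $R\le CL$ such that $U$ lies in the ball of radius $R$ about $0$. Let $\mathcal B$ be the concentric ball of radius $R+1$.

\emph{Step 2: $W$ is small on $\mathcal B$.} On $\widehat U$ we have $|W|\le3$ and $\phi=\Gamma(F)+(0,e^{-\kappa_\Gamma(F)}W)$. So Lemma \ref{model} gives
\begin{equation}\label{ReW}
|\re W|\le C\eta^{1-\gamma}+\eta^{10\gamma}|W|+2\varepsilon_0|W|^{1+\alpha}.
\end{equation}
In particular $W$ omits the ray $[\eta^{1-2\gamma},\infty)$.

Suppose that $|W(\zeta_1)|\le\frac12\eta^{1-2\gamma}$. The Schwarz--Pick lemma for the slit plane gives $|W|\le C\eta^{1-2\gamma}$ on the unit ball about $\zeta_1$. By \eqref{ReW}, $|\re W|\le C\eta^{1-\gamma}$ on that ball. Hence $dW(\zeta_1)$ has hyperbolic norm at most $C\eta^{1-\gamma}$. Since $|W(0)|\le2\eta$ and $L\eta^\gamma$ is small, continuation along geodesics from $0$ gives $|W|\le CL\eta^{1-\gamma}<\frac12\eta^{1-2\gamma}$ on $\mathcal B$.

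\emph{Step 3.} On $\mathcal B$ we now have $|A\circ\phi-A(\Gamma(F))|\le C|W|^\alpha\le\eta^{10\gamma}$. By \eqref{m1}, the holomorphic function $\kappa_\phi-\kappa_\Gamma(F)$ vanishes at $0$ and has imaginary part $O(\eta^{10\gamma})$ on $\mathcal B$. Its differential has hyperbolic norm $O(\eta^{10\gamma})$ on the ball of radius $R$, so the function is $O(L\eta^{10\gamma})$ on $U$. Thus $J_\phi=J_\Gamma(F)+O(L\eta^{10\gamma})$ on $U$. By \eqref{m2} and \eqref{m3},
\[
S_\phi=J_\Gamma(F)\,\delta\circ\phi+O(E)=S_\Gamma(F)+\re W+O(E).\qedhere
\]
\end{proof}

\subsection{The key estimate}
We use the planar case of the Alt--Caffarelli--Friedman formula \cite[Lemma 5.1]{ACF}; see also \cite[Chapter 2]{PSU}. It states the following. If $u_1,u_2\ge0$ are continuous and subharmonic on $D_R$, with $u_1u_2=0$ and $u_1(0)=u_2(0)=0$, then
\[
r\longmapsto r^{-4}\int_{D_r}|\nabla u_1|^2\int_{D_r}|\nabla u_2|^2
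\]
is nondecreasing on $(0,R)$.

\begin{lemma}\label{twophase}
Let $q$ be bounded, continuous and superharmonic on $D_{3/4}$, and harmonic on $\{q>0\}$. Then $|\nabla q|\le C\sup|q|$ on $\{q>0\}\cap\overline D_{1/2}$.
\end{lemma}

\begin{proof}
Let $q(\zeta_1)>0$ and $|\zeta_1|\le1/2$. Both $(q-q(\zeta_1))^+$ and $(q(\zeta_1)-q)^+$ are subharmonic. Apply the formula to them, with centre $\zeta_1$. The limit as $r\to0$ is $\frac{\pi^2}4|\nabla q(\zeta_1)|^4$. The value at $r=1/8$ is at most $C\sup|q|^4$, by Caccioppoli's inequality.
\end{proof}

Keep $\Gamma,\phi,F,W,U$ as in Lemma \ref{transfer}. Let $\nu=\mu|_{\overline D_{b^4}}$ and $M=|\nu|$. Let $P$ be the Green potential of $\nu$ in $D_{b^3}$. It is continuous, because $S_\Gamma$ is continuous and $\nu\le\mu$. From \eqref{jensen} with $t=E$, and from the definition of $P$,
\begin{equation}\label{P}
0\le P\le C(ML+E),\qquad P(0)=N_\Gamma(b^4)+M\log\tfrac1b .
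\end{equation}
Let $\rho\le1/2$ be maximal with $|F|\le b^3$ on $\overline D_\rho$. Then $\overline D_\rho\subset U$.

\begin{lemma}\label{key}
On $D_\rho$ we have $P(F)-S_\phi\le CL(M\rho+E)$.
\end{lemma}

\begin{proof}
Let $E_1=CE\ge E$ bound the error in Lemma \ref{transfer}. There is a constant $c_0\in(0,1)$ with $P\ge c_0M$ on $\overline D_{b^4}$. If $\rho=1/2$ or $c_0M\le4E_1$, the lemma follows from \eqref{P}. So assume that $\rho<1/2$ and $\vartheta:=4E_1/(c_0M)<1$. Then $P\le CML$.

Put $U'=U\cap\{|F|<b^3\}$. Every boundary point of $U'$ in $D_{b^2}$ lies in $U$ and has $|F|=b^3$. Let $\sigma$ be the Riesz measure of $P(F)$ on $U'$. It is supported in $U\cap\{|F|\le b^4\}$, which is relatively closed in $D_{b^2}$. Let $G\sigma$ be its Green potential in $D_{b^2}$.

\emph{Step 1: $P(F)-G\sigma\le CML\rho$ on $D_\rho$.} The normal derivative of $P$ on $\partial D_{b^3}$ is $O(M)$. So, for a large constant $C_0$, extending $P$ by $-C_0M\log(|\xi|/b^3)$ gives a superharmonic function on $\C$. Hence
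\[
Q=\begin{cases}P(F)&\text{on }U',\\ -C_0M\log^+(|F|/b^3)&\text{on }D_{b^2}\setminus U'\end{cases}
\]
is continuous and superharmonic on $D_{b^2}$, and $|Q|\le CML$. Its Riesz measure dominates $\sigma$, so $0\le G\sigma\le CML$.

The function $q=Q-G\sigma$ is superharmonic, harmonic on $U'$, and nonpositive outside $U'$. It is continuous, since $G\sigma$ is harmonic off the support of $\sigma$. By Lemma \ref{twophase}, $q^+$ is $CML$-Lipschitz on $\overline D_{1/2}$. At some point of $\partial D_\rho$ we have $|F|=b^3$, and there $q\le0$. Thus $q\le CML\rho$ on $D_\rho\subset U'$.

\emph{Step 2: $G\sigma\le S_\phi+CLE$.} On $U'$ put
\[
Y=S_\Gamma(F)+\re W-\vartheta P(F)+2E_1 .
\]
This function is continuous and superharmonic, with Riesz measure at least $(1-\vartheta)\sigma$. By Lemma \ref{transfer},
\[
E_1-\vartheta P(F)\le Y-S_\phi\le3E_1-\vartheta P(F).
\]
So $Y>S_\phi$ near $\partial U'\cap D_{b^2}$, and $Y<S_\phi$ near the support of $\sigma$.

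Let $\widetilde S=\min\{S_\phi,Y\}$ on $U'$, and $\widetilde S=S_\phi$ on the rest of $D_{b^2}$. Then $\widetilde S$ is superharmonic, its Riesz measure is at least $(1-\vartheta)\sigma$, and $\widetilde S\ge-\vartheta\sup P\ge-CLE$. The Riesz decomposition gives
\[
(1-\vartheta)G\sigma\le\widetilde S+CLE\le S_\phi+CLE .
\]
Since also $\vartheta\,G\sigma\le CLE$, Step 2 follows. The two steps together prove the lemma.
\end{proof}

\subsection{Estimates for discs through $p$}
Put $L_p=\log(1/\delta_p)$ and $s_*=\eta_0/2$.

\begin{proposition}\label{hor}
Let $\tau\le s_*$ and $\lambda(\tau)\ge\delta_p$. Then every disc $\phi=(f,g)$ with $\phi(0)=p$ satisfies
\[
|f(\zeta)-z_0|\le C\tau L_p|\zeta|\qquad\text{for }|\zeta|\le c/L_p .
\]
\end{proposition}

\begin{proof}
Let $K=1+\gamma=b^{-6}$, $s_i=K^i\tau$ and $L_i=\log(1/\lambda(s_i))$. Let $i\ge0$ be the first index for which $s_{i+1}>s_*$ or $L_{i+1}\ge L_i/K$. Then $1\le L_i\le L_p$ and $s_iL_i\le\tau L_p$.

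If $s_{i+1}>s_*$, then $\tau L_p\ge s_*/K$, and the Schwarz lemma gives the claim.

Otherwise put $s=s_{i+1}$ and $\eta=2\lambda(s)$. Then $\delta_p\le\eta\le2s\le\eta_0$, $L\le L_i$, and
\[
\lambda(s_i)\ge\max\{\delta_p,(\eta/2)^{1+\gamma}\}.
\]
Choose a graph $\Gamma$ of radius $s$ and height at most $\eta$. Lemma \ref{new} with $a=b^5$ gives $N_\Gamma(b^4)\ge\lambda(s_i)-CE$. By \eqref{P} it follows that $M\ge c\eta^{1+\gamma}/L$. So $LE/M$ is as small as we wish when $\eta_0$ is small.

Since $S_\phi(0)=\delta_p+O(E)$, formula \eqref{P} and Lemma \ref{key} give
\[
M\log\tfrac1b-CE\le P(0)-S_\phi(0)\le CL(M\rho+E).
\]
Hence $\rho\ge c/L\ge c/L_p$. On $D_\rho$ the Schwarz lemma gives
\[
|f-z_0|\le s|\zeta|/\rho\le Cs_iL_i|\zeta|\le C\tau L_p|\zeta| .\qedhere
\]
\end{proof}

Define
\[
\V(p)=\sup\{r^\gamma m:\ m>0,\ \text{some graph for $p$ has radius $r$ and height }\delta_p-m\}.
\]
Radii are at most $1$, heights are positive, and $\lambda(\delta_p/2)\le\delta_p/2$. Therefore
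\begin{equation}\label{Vsize}
\delta_p^{1+\gamma}/4\le\V(p)\le\delta_p .
\end{equation}

\begin{proposition}\label{box}
Let $\Gamma(\xi)=(z_0+r\xi,\psi(\xi))$ be a graph of height $\delta_p-m$ with $r^\gamma m\ge\V(p)/2$. Let $\phi=(f,g)$ be a disc with $\phi(0)=p$, and let $F=(f-z_0)/r$. Then for $|\zeta|\le c/L_p$,
\[
|F(\zeta)|\le CL_p|\zeta|,\qquad |g(\zeta)-\psi(F(\zeta))-m|\le CmL_p|\zeta| .
\]
\end{proposition}

\begin{proof}
Take $\eta=\delta_p$, so that $L=L_p$. By \eqref{Vsize}, $m\ge\eta^{1+\gamma}/8$ and $r\ge c\eta\ge\eta^2$. In particular $LE/m$ is as small as we wish. By the definition of $\V$,
\begin{equation}\label{ext}
\lambda(s)\ge\delta_p-2(r/s)^\gamma m\qquad\text{for all }s>0 .
\end{equation}

\emph{The first estimate.} Fix $C_1>1$ with $(b\sqrt{C_1}/2)^\gamma>6$, and put $\tau=C_1r$. If $\tau>s_*$, use the Schwarz lemma. Otherwise, by Proposition \ref{hor}, it suffices to show that $\lambda(\tau)\ge\delta_p$.

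Suppose instead that there is a graph $\Gamma'$ of radius $\tau$ and height less than $\delta_p$. By \eqref{Nup}, $N_{\Gamma'}(1/2)\le\delta_p+CE$. Apply Lemma \ref{transfer} to the graph $\Gamma'$ and the disc $\Gamma$. It shows that on $D_{b^2}$ the function $S_\Gamma(\zeta)-S_{\Gamma'}(\zeta/C_1)$ is within $CE$ of a harmonic function. Hence
\[
N_{\Gamma'}\big(1/(2C_1)\big)\le N_\Gamma(1/2)+CE\le\delta_p-m+CE .
\]
By convexity in $\log a$, we get $N_{\Gamma'}(1/(2\sqrt{C_1}))\le\delta_p-m/2+CE$. Lemma \ref{new} now gives $\lambda(b\sqrt{C_1}\,r/2)\le\delta_p-m/3$. This contradicts \eqref{ext}.

\emph{The second estimate.} Use the notation of Lemma \ref{key} for $\Gamma$ and $\phi$. The first estimate gives $\rho\ge c/L$. By Lemma \ref{new} and \eqref{ext},
\[
N_\Gamma(b^4)\ge\lambda(b^5r)-CE\ge\delta_p-Cm .
\]
The function $H=S_\Gamma-P$ is nonnegative on $D_{b^3}$ and harmonic on $D_{b^4}$. By \eqref{P} and \eqref{Nup},
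\[
H(0)+M\log\tfrac1b=S_\Gamma(0)-N_\Gamma(b^4)\le Cm .
\]
So $M\le Cm$, and Harnack's inequality gives $H\le Cm$ on $D_{1/2}$.

On $D_{\rho/2}$ we have $|F|<1/2$. There Lemmas \ref{transfer} and \ref{key} give
\[
\re W=S_\phi-P(F)-H(F)+O(E)\ge-CL(m\rho+E)-Cm\ge-CmL\rho .
\]
Also $W(0)=A(p)m$. The Borel--Carath\'eodory inequality gives $|W-W(0)|\le CmL|\zeta|$ on $D_{\rho/4}$. Hence $|g-\psi(F)|\le Cm$ for $|\zeta|\le c/L$. The function $g-\psi(F)$ equals $m$ at $0$, so the Schwarz lemma finishes the proof.
\end{proof}

\subsection{End of the proof}
Let $\Gamma$ and $\phi$ be as in Proposition \ref{box}, and let $0<|\zeta|\le c/L_p$. Put
\[
p'=\phi(\zeta),\qquad x=CL_p|\zeta|,\qquad v=g(\zeta)-\psi(F(\zeta))-m .
\]
Then $|F(\zeta)|\le x$ and $|v|\le xm$. After decreasing $c$ we have $x\le1/4$.

The number $v'=v+2xm$ satisfies $\re v'\ge|\im v'|$ and $|v'|\le3xm<x/3$. Translation by $(0,v')$ therefore does not decrease $\delta$. By \eqref{room}, the map $\Gamma+(0,v')$ sends $D(F(\zeta),1-2x)\subset D_{1-x}$ into $\Omega\cap\D^2$. Its value at $F(\zeta)$ is $p'-(0,(1-2x)m)$. So it defines a graph for $p'$ of radius $(1-2x)r$ and height $\delta(p')-(1-2x)m$.

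Letting $r^\gamma m\to\V(p)$, we obtain $\V(p')\ge(1-2x)^{1+\gamma}\V(p)$. Put $\Phi=\log\log(1/\V)$. Since $\log(1/\V(p))\ge L_p$, it follows that
\[
\Phi(\phi(\zeta))\le\Phi(\phi(0))+C|\zeta|\qquad\text{for }|\zeta|\le c/L_p ,
\]
for every disc $\phi$ whose centre $p$ is close to $0$. Applied to small affine discs, this shows that $\Phi$ is locally Lipschitz. So Lemma \ref{crit} applies. By \eqref{Vsize}, $\Phi=\log\log(1/\delta)+O(1)$.

Return to the original coordinates, and put
\[
\Theta(p)=\log\log\big(3+1/\dist(p,\partial\Omega)\big).
\]
Cover $\partial\Omega$ by finitely many of the neighbourhoods given by Lemma \ref{crit}. We find $c,C>0$ such that $k_\Omega(p,p')<c$ implies $|\Theta(p)-\Theta(p')|\le C$. This is clear when neither point is near the boundary, and otherwise it follows from the lemma. Since $k_\Omega$ is a length metric,
\[
|\Theta(p)-\Theta(p_0)|\le C\big(1+k_\Omega(p_0,p)\big)\qquad\text{for all }p\in\Omega .
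\]
This is the stated estimate, and it implies completeness. \qed

\section{Dimension three}\label{s:three}

By \cite{E2} there is a smooth plurisubharmonic function $\varrho$ on $\C^2$ such that $\{|w|^2+\varrho(z)<1\}\subset\C^3$ is a smoothly bounded domain with a Kobayashi--Cauchy sequence tending to the boundary point $(0,1)$. So Theorem \ref{B} fails in $\C^3$.

The same example shows that Theorem \ref{A}(b) fails in $\C^3$, even for smooth Minkowski functions. Take $M$ large. On a small ball, form a regularized maximum of $-\frac12\log(1-\varrho)$ and $\frac M2\log(1+|z|^2)-1$. This gives a smooth plurisubharmonic function $u$ on $\C^2$, equal to the first function near $0$ and to the second outside the ball. Then $h(z,w)=|w|e^{u(z/w)/M}$ is the Minkowski function of a smoothly bounded balanced pseudoconvex domain.

Near $(0,1)$, the map $(z,w)\mapsto w^{1/M}(z,1)$ identifies the two domains. Restricting discs as in the proof of Lemma \ref{crit} shows that the image of a tail of the Cauchy sequence is again Cauchy. Hence this balanced domain is not Kobayashi complete.

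\begin{thebibliography}{9}
\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984), 431--461.
\bibitem{Ba} T. J. Barth, \emph{The Kobayashi indicatrix at the center of a circular domain}, Proc. Amer. Math. Soc. 88 (1983), 527--530.
\bibitem{BF} E. Bedford and J. E. Forn\ae ss, \emph{A construction of peak functions on weakly pseudoconvex domains}, Ann. of Math. 107 (1978), 555--568.
\bibitem{PL} G. Buzzard, J. E. Forn\ae ss, E. A. Gavosto and S. G. Krantz, \emph{The several complex variables problem list}, arXiv:math/9509202.
\bibitem{E1} A. Edigarian, \emph{A two-dimensional counterexample for Kobayashi completeness of balanced domains}, arXiv:2609.07697.
\bibitem{E2} A. Edigarian, \emph{Kobayashi completeness of pseudoconvex domains: finite type and a smooth counterexample}, arXiv:2610.28833.
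\bibitem{Gr} I. Graham, \emph{Boundary behavior of the Carath\'eodory and Kobayashi metrics on strongly pseudoconvex domains in $\C^n$ with smooth boundary}, Trans. Amer. Math. Soc. 207 (1975), 219--240.
\bibitem{JP} M. Jarnicki and P. Pflug, \emph{A counterexample for Kobayashi completeness of balanced domains}, Proc. Amer. Math. Soc. 112 (1991), 973--978.
\bibitem{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva, \emph{Regularity of Free Boundaries in Obstacle-Type Problems}, Grad. Stud. Math. 136, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
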